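\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\newcommand{\g}{\mathfrak{g}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Gb}{\overline{G}}

\title{Gaudin bases, spin networks,\\ and the Ponzano--Regge formula in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This paper extends the Ponzano--Regge asymptotic formula for $6j$-symbols from $SU(2)$ to every compact, simple and simply connected Lie group.

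Let $G$ be such a group, of dimension $D$ and rank $r$. Let $z$ be the order of its centre, and $\Gb$ its adjoint group. We identify the Lie algebra $\g$ with its dual by an invariant scalar product. We write $\mathfrak t$ for the Lie algebra of a maximal torus $T$, $\rho$ for the half sum of the positive roots, and $V_\lambda$ for the irreducible unitary representation of highest weight $\lambda$.

Let $\Gamma$ be a connected trivalent graph with vertex set $\cV$, set of oriented edges $\cE$, and first Betti number $b$. Thus $|\cV|=2b-2$ and $|\cE|=3b-3$. We order the three half-edges at each vertex. Given dominant weights $\lambda_e$, put $V_{\lambda_e}$ on the initial half of $e$ and its dual on the final half. Let $\mathrm{Inv}_v$ be the space of invariants in the tensor product of the three representations at $v$. Given unit vectors $\iota_v\in\mathrm{Inv}_v$, contraction along the edges produces a number
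$$
\langle\Gamma;\lambda,\iota\rangle\in\C,
$$
the value of the spin network. For the complete graph $K_4$ this is the $6j$-symbol of $G$.

If $G=SU(2)$, every $\mathrm{Inv}_v$ has dimension at most one, and up to a phase the $6j$-symbol depends only on six spins $j_e$. Suppose that the $j_e+\frac12$ are the edge lengths of a Euclidean tetrahedron, with volume $V$ and exterior dihedral angles $\vartheta_e$. Ponzano and Regge \cite{PR} predicted that for large spins the symbol behaves as
\begin{equation}\label{eq:PR}
\frac{1}{\sqrt{12\pi V}}\,\cos\Big(\sum_e\big(j_e+\tfrac12\big)\vartheta_e+\frac\pi4\Big).
\end{equation}
This was proved by Roberts \cite{Ro}. Derivations from the semiclassical theory of integrable systems are given in \cite{Ch} and \cite{AH}, and other graphs are treated in \cite{CM}.

In higher rank the dimension of $\mathrm{Inv}_v$ is unbounded, and the weights no longer determine a tetrahedron. For the unitary groups, it is known from \cite{CSW} and \cite{ACF} that the \emph{norm} of the $6j$-symbol, viewed as a map between multiplicity spaces, detects the existence of a tetrahedron of Hermitian matrices with prescribed spectra. If one exists, the norm has an inverse polynomial lower bound along a suitable sequence of weights; otherwise it decays exponentially. In \cite{ACF} the multiplicities are singled out as the difficulty in extending the finer results known for $SU(2)$.

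We shall obtain an analogue of (\ref{eq:PR}), with amplitude and oscillating phase, for the individual entries of the $6j$-symbol in a natural basis. The following definitions describe the basis and the ingredients of the formula.

Let $f_1=|\cdot|^2,f_2,\ldots,f_r$ be homogeneous generators of the real invariant polynomials on $\g$, of degrees $d_i$. For $A,B\in\g$ write
$$
f_i(xA+yB)=\sum_{j=0}^{d_i}f_{ij}(A,B)\,x^{d_i-j}y^j .
$$
Let $H_1,\ldots,H_N$ be the $f_{ij}$ with $1\le j\le d_i-2$; here $N=(D-3r)/2$. Together with $f_i(A)$, $f_i(B)$ and $f_i(-A-B)$, they have the same linear span as all the $f_{ij}$.

The two-point \emph{Gaudin algebra} $\mathcal A\subseteq\big(U\g_\C\otimes U\g_\C\big)^G$ is a commutative algebra which quantizes the $f_{ij}$ \cite{FFR}, \cite{Ry1}. It acts on $\mathrm{Inv}_v$ through the first two factors, by normal operators and with simple joint spectrum \cite{Ry3}. Hence it determines an orthonormal basis, up to phases. Each $H_a$ is the principal symbol of a Hermitian element $\widehat H_a\in\mathcal A$ with the parity properties of Lemma \ref{lem:parity} below, and we fix such elements.

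\begin{defn}\label{def:label}
A \emph{Gaudin colouring} of $\Gamma$ is a pair $(\lambda,\iota)$ in which each $\iota_v$ is a unit eigenvector of $\mathcal A$. Its \emph{label} $c$ has the components $c_{ei}$, $c_{va}$ given by
$$
c_{ei}=f_i(\lambda_e+\rho),\qquad \widehat H_a\,\iota_v=c_{va}\,\iota_v .
$$
Thus $c\in\R^m$, with $m=r|\cE|+N|\cV|=(b-1)D$. The \emph{size} of the colouring is $k=\big(\sum_e|\lambda_e+\rho|^2\big)^{1/2}$.
\end{defn}

The classical counterpart of the label is a function on $T^*G^{\cE}=(G\times\g)^{\cE}$, trivialized by left translations. A point $(g,\xi)$ assigns $\xi_e$ to the initial half of $e$ and $-\Ad_{g_e}\xi_e$ to the final half. Let $A_v,B_v,C_v$ be the three vectors so assigned at $v$, and call $(g,\xi)$ \emph{closed} if $A_v+B_v+C_v=0$ for all $v$. Set
$$
F=\big(f_i(\xi_e),\,H_a(A_v,B_v)\big):T^*G^{\cE}\rightarrow\R^m .
$$
We let $t>0$ act on $\R^m$ by the dilations for which $F(g,t\xi)=t\cdot F(g,\xi)$.

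The closed points with all $g_e=1$ form a vector space $\cZ$. The components off a spanning tree identify $\cZ$ with $\g^b$. If $\Gamma=K_4$, then $\cZ$ is the space of tetrahedra in $\g$ up to translation, the vertices of $\Gamma$ corresponding to the faces.

\begin{defn}\label{def:regular}
Let $\Delta(L)$ be the coefficient of $t^r$ in $\det(t-\ad L)$. It is a polynomial in the $f_i(L)$. Hence on closed points the binary form $\Delta_v=\Delta(xA_v+yB_v)$ is a polynomial function of $c=F(g,\xi)$. We call $c\in\R^m$ \emph{regular} if:
\begin{enumerate}
\item every $\Delta_v$ is non-zero and has no repeated complex linear factor;
\item $c$ is a regular value of $F|_{\cZ}$.
\end{enumerate}
In this case $\cZ\cap F^{-1}(c)$ is a finite union of free $\Gb$-orbits (see Lemma \ref{lem:pencil}). The set of these orbits is denoted by $\cT(c)$.
\end{defn}

\begin{defn}\label{def:amplitude}
Let $c$ be a regular label, and let $y\in\cT(c)$.
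\begin{enumerate}
\item Near $c$, replace the coordinates $c_{ei}$ by the dominant vectors $\ell_e\in\mathfrak t$ with $f_i(\ell_e)=c_{ei}$. We use the measure $\prod d\ell_e\prod dc_{va}$, where the weight lattice has covolume one for $d\ell_e$.
\item Give $\g$ the Plancherel measure, which is $(2\pi)^{-D}\mathrm{vol}(G)$ times the Euclidean one, and give $\cZ\cong\g^b$ the product measure. Restrict the latter to a small neighbourhood of $y$ and push it forward by $F$. The density of the result at $c$ is $\nu(y)$.
\item Let $(M_v,\omega)$ be the symplectic reduction at $0$ of the product of the three adjoint orbits at $v$, those through $\pm(\lambda_e+\rho)$. Push forward $(\omega/2\pi)^N/N!$ by $(H_1,\ldots,H_N)$. The density of the result at $(c_{va})_a$ is $\beta_v$. If $N=0$, then $\beta_v=1$.
\item The \emph{amplitude} of $y$ is
\begin{equation}\label{eq:amplitude}
a(y)=\left(\frac{z^{|\cV|-1}\,\nu(y)}{\prod_e\dim V_{\lambda_e}\,\prod_v\beta_v}\right)^{1/2}.
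\end{equation}
By Weyl's dimension formula, it is homogeneous of degree $-\kappa$ under dilations of $c$, where $\kappa=|\cE|(D-r)/4-D/2$.
\end{enumerate}
\end{defn}

\begin{defn}\label{def:action}
Let $\widetilde\Lambda_c$ be the set of closed points with $F=c$. The \emph{action} of a path $\gamma$ in $\widetilde\Lambda_c$ is
$$
S(\gamma)=\int_\gamma\sum_e\big\langle\xi_e,g_e^{-1}dg_e\big\rangle .
$$
If $\gamma$ joins two elements of $\cT(c)$, it has a Keller--Maslov index $\sigma(\gamma)\in\mathbb Z/8$, whose definition is recalled in \S\ref{sec:proof1}. The index is unchanged by continuous deformations of $\gamma$ and of the regular point $c$.
\end{defn}

The action has the form of a Regge action. We shall see that any two points of $\widetilde\Lambda_c$ can be joined as follows: use the Hamiltonian flows of the $\ell_e$ for times $\Theta_e\in\mathfrak t$, then those of the $H_a(A_v,B_v)$ for times $s_{va}$, and then gauge transformations. For such a path, Euler's identity gives
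\begin{equation}\label{eq:regge}
S(\gamma)=\sum_e\langle\lambda_e+\rho,\Theta_e\rangle+\sum_{v,a}\deg(H_a)\,c_{va}\,s_{va}.
\end{equation}

Finally, let $\theta$ be a Chevalley involution of $G$, so that $\theta=-1$ on $\mathfrak t$. The \emph{mirror image} of $y\in\cT(c)$ is $y^\dagger=-\theta y\in\cT(c)$.

\begin{thm}\label{thm:main}
Let $\mathcal K\subseteq\R^m$ be compact. The following hold as $k\rightarrow+\infty$, uniformly over the Gaudin colourings with $k^{-1}\cdot c\in\mathcal K$.
\begin{description}
\item[i):] If $\mathcal K\cap F(\cZ)=\emptyset$, then $\langle\Gamma;\lambda,\iota\rangle=O(k^{-\infty})$.
\item[ii):] Suppose that $\mathcal K$ consists of regular points of $F(\cZ)$. Then $\widetilde\Lambda_c$ is connected. Fix $y_0\in\cT(c)$, and paths $\gamma_y$ from $y_0$ to each $y\in\cT(c)$ which have bounded length after $\xi$ is rescaled by $1/k$. Then
$$
\langle\Gamma;\lambda,\iota\rangle=\varepsilon\sum_{y\in\cT(c)}a(y)\,
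e^{iS(\gamma_y)+i\pi\sigma(\gamma_y)/4}+O\big(k^{-\kappa-1}\big),
$$
where the unimodular factor $\varepsilon$ can be absorbed in the phase of one $\iota_v$.
\item[iii):] If in addition $b\ge3$, then $y^\dagger\neq y$ for all $y$. For a suitable choice of phases the spin network is real, and
$$
\langle\Gamma;\lambda,\iota\rangle=\sum_{\{y,y^\dagger\}}\pm\,2a(y)\,
\cos\Big(\frac{S(\gamma'_y)}2+\frac{\pi\sigma(\gamma'_y)}8\Big)+O\big(k^{-\kappa-1}\big).
$$
Here $\gamma'_y$ is a path as above from $y^\dagger$ to $y$, and the relative signs are those dictated by ii).
\end{description}
\end{thm}

Let us compare this with (\ref{eq:PR}). For $G=SU(2)$ and $\Gamma=K_4$, the set $\cT(c)$ consists of a tetrahedron and its mirror image. Put $J_e=j_e+\frac12=|\xi_e|$. The Plancherel measure is $2/\pi$ times Lebesgue measure on $\R^3$, and $d\ell_e=2\,dJ_e$. Near one orbit, Lebesgue measure on $\R^9$ pushes forward to $8\pi^2(6V)^{-1}\prod J_e\,dJ_e$. Hence $\nu(y)=\prod J_e/(6\pi V)$, and (\ref{eq:amplitude}) gives $2a(y)=(12\pi V)^{-1/2}$. The mirror image is reached by turning each edge through twice its dihedral angle, so that (\ref{eq:regge}) gives $S/2=\sum J_e\vartheta_e$.

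Our second result shows that, for every $G$, Theorem \ref{thm:main} covers the generic $6j$-symbol and that the oscillatory regime does occur. It also describes this regime completely for $SU(3)$.

\begin{thm}\label{thm:tetra}
Let $\Gamma=K_4$, so that $\kappa=D-3r/2$.
\begin{description}
\item[i):] The non-regular points lie in a proper real algebraic subset of $\R^m$, and $F(\cZ)$ has non-empty interior. Every regular point of $F(\cZ)$ is a limit of dilated labels of Gaudin colourings with $k\rightarrow+\infty$.
\item[ii):] Let $G=SU(3)$, and view $\cZ$ as the space of linear maps $L$ from $\R^3$ to the traceless Hermitian matrices. Then $\R^m$ is identified with the space of real cubic forms
$$
p_c(t,w)=t^3+p_2(w)\,t+p_3(w)\qquad(w\in\R^3),
$$
in such a way that $F(L)=c$ means $\det(t+L(w))=p_c$. Suppose that condition 1 of Definition \ref{def:regular} holds and that the complex cubic surface $p_c=0$ is smooth. Then $c$ is regular. If $p_c(\cdot,w)$ has only real roots for every real $w$, then $\cT(c)$ has exactly $16$ elements; otherwise it is empty.
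\end{description}
\end{thm}

Thus a generic $6j$-symbol of $SU(3)$ is either rapidly decreasing or, up to $O(k^{-6})$, a sum of eight cosines with amplitudes of order $k^{-5}$.

To prove Theorem \ref{thm:main}, we view the spin network as the value at the identity of a joint eigenfunction on $G^b$, and show that this eigenfunction is a Lagrangian state. For $SU(2)$ this is the strategy of \cite{Ch} and \cite{AH}, where other phase spaces are used. The resolution of multiplicities by commuting operators is also an established idea; see \cite{CPV} for $SU(3)$ and \cite{HKRW} for Gaudin algebras.

Two further facts are needed in higher rank. The operators must have vanishing subprincipal symbols, since otherwise the phases would be undetermined at order one. Moreover, the Lagrangian must be connected, since otherwise an eigenfunction could distribute its mass among the components in an unknown way. For unitary groups, connectedness follows from Vinnikov's description of definite determinantal representations of plane curves \cite{Vi}. We prove it for all $G$ by loop group factorization, a device familiar from integrable systems \cite{RS}. The number $16$ comes from a theorem of Buckley and Ko\v{s}ir \cite{BK}.

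We do not treat non-regular labels, such as the caustics and the weights near a wall, and we do not compute the indices $\sigma$ in closed form.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof1}

We begin with the choice of the operators. Principal symbols in an enveloping algebra are normalized so that $-ix$, for $x\in\g$, has symbol $\langle\cdot,x\rangle$. Let $Q\mapsto Q^t$ and $Q\mapsto Q^*$ be the linear and the antilinear anti-automorphism extending $x\mapsto-x$ on $\g$.

\begin{lem}\label{lem:parity}
If $d=\deg H_a$, there is $Q=\widehat H_a\in\mathcal A$ of order $d$ and principal symbol $H_a$ such that
\begin{equation}\label{eq:parity}
Q^*=Q,\qquad Q^t=\theta Q=(-1)^dQ .
\end{equation}
\end{lem}

\textit{Proof.} The algebra $\mathcal A$ is the image of the Feigin--Frenkel centre $\mathfrak z\subseteq U(s^{-1}\g_\C[s^{-1}])$ under evaluation at $s=1$ and $s=-1$. It contains elements of order $d_i$ with symbols $f_{ij}$ \cite{Ry1}. By \cite{Ry2}, $\mathfrak z$ is the centralizer of $\sum_l(x_ls^{-1})^2$, where $(x_l)$ is an orthonormal basis of $\g$. This element is fixed by the three commuting involutions $*$, $t$ and $\theta$. Hence they preserve $\mathfrak z$, and therefore $\mathcal A$.

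Since $\theta\xi$ is conjugate to $-\xi$ for every $\xi\in\g$, the maps $Q\mapsto Q^*$, $(-1)^dQ^t$, $(-1)^d\theta Q$ all preserve the symbol $H_a$. It remains to average over the group they generate.
\hfill Q.E.D.

\medskip

The central element of $U\g_\C$ that acts on $V_\lambda$ by $f_i(\lambda+\rho)$ has symbol $f_i$. It satisfies (\ref{eq:parity}) as well, because passing to the dual representation replaces $\lambda+\rho$ by a Weyl conjugate of its negative.

Insert $g_e\in G$ on each edge before contracting. This gives a function $\Phi$ on $G^{\cE}$, invariant under the gauge group $G^{\cV}$. By Schur orthogonality, for the Haar probability measure,
\begin{equation}\label{eq:norm}
u=\Big(\prod_e\dim V_{\lambda_e}\Big)^{1/2}\Phi\quad\text{has norm one, and}\quad
\Phi(1)=\langle\Gamma;\lambda,\iota\rangle .
\end{equation}
The copy of $\g$ at a half-edge acts on functions by right or left translation of $g_e$. The central elements above and the $\widehat H_a$ thus become commuting, symmetric, gauge invariant differential operators $P_1,\ldots,P_m$. Their principal symbols are the components $F_j$ of $F$, and $P_ju=c_ju$.

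The gauge transformations that are trivial at one chosen vertex act freely on $G^{\cE}$. The quotient is $X=G^b$, obtained by setting $g_e=1$ on a spanning tree, and the remaining group $G$ acts on $X$ by conjugation. Write $n=bD=m+D$ for the dimension of $X$, and $\mu:T^*X\rightarrow\g$ for the moment map.

The function $u$, the Haar measure, the $P_j$, the map $F$ and the Liouville form all descend to $X$ or $T^*X$. The fibre $T_1^*X$ is $\cZ$, and $\widetilde\Lambda_c$ projects onto
$$
\Lambda_c=\{\mu=0,\ F=c\}\subseteq T^*X .
$$
By (\ref{eq:parity}), an operator $P_j$ of order $d$ has transpose $(-1)^dP_j$. Transposition changes the sign of the covector in the Weyl symbol. Hence, on half-densities, \emph{the subprincipal symbol of $P_j$ vanishes}. The same holds for the vector fields that generate conjugation.

To describe $\Lambda_c$ we first consider a single vertex. We use the following results of Kostant \cite{K2}. If $L\in\g_\C$ is regular, the differentials $df_i(L)$ are independent, their common kernel is $[\g_\C,L]$, and the centralizer of $L$ in $\Gb_\C$ is connected and abelian. Regular elements with the same invariants are conjugate.

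\begin{lem}\label{lem:pencil}
Let $A,B\in\g$, and suppose that $\Delta(xA+yB)$ is non-zero and has no repeated factor. Then:
\begin{enumerate}
\item $xA+yB$ is regular for all $(x,y)\in\C^2\setminus\{0\}$;
\item the map $(f_{ij}):\g^2\rightarrow\R^{3r+N}$ is a submersion at $(A,B)$;
\item the stabilizer of $(A,B)$ in $\Gb$ is trivial.
\end{enumerate}
\end{lem}

\textit{Proof.} Up to sign, $\Delta(L)$ is a sum of minors of $\ad L$ of size $D-r$. If $L$ is not regular, then $\ad L$ has rank at most $D-r-2$, so these minors vanish to second order at $L$. This proves 1.

Put $L=xA+yB$. By 1 there is an exact sequence of bundles on $\mathbb P^1$,
\begin{equation}\label{eq:sequence}
\g_\C\otimes\cO\xrightarrow{\ \ad L\ }\g_\C\otimes\cO(1)\xrightarrow{\ (df_i(L))\ }\bigoplus_i\cO(d_i)\longrightarrow0 .
\end{equation}
The kernel of the second map is a quotient of a trivial bundle, so its $H^1$ vanishes. Hence the second map is onto on global sections, where it is the complexified differential of $(f_{ij})$. This proves 2.

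Suppose that $s\neq1$ in $\Gb$ fixes $A$ and $B$. Its fixed subalgebra has rank $r$ and a non-zero orthogonal complement $\mathfrak m$. Then $\Delta(L)$ is divisible by $\det(\ad L|_{\mathfrak m})$. This is the square of a Pfaffian, against the hypothesis.
\hfill Q.E.D.

\begin{lem}\label{lem:connected}
Under the same hypothesis, the fibre of $(f_{ij})$ through $(A,B)$ is connected.
\end{lem}

\textit{Proof.} A bar denotes conjugation with respect to the compact form. Put $Y=(A+iB)/2$ and $L(w)=Y+w\overline Y$. Then $L(w)$ is regular for all $w\in\C$, and
\begin{equation}\label{eq:reality}
\overline{L(w)}=w^{-1}L(w)\qquad(|w|=1).
\end{equation}
Conversely, a comparison of Fourier coefficients shows that any holomorphic map from the disc to $\g_\C$ with boundary values satisfying (\ref{eq:reality}) arises from a pair in this way. Two pairs lie in the same fibre exactly when they give the same functions $f_i(L(w))$. Let $L'$ come from a second pair in our fibre.

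We first find a holomorphic $g:\C\rightarrow\Gb_\C$ with $L'=\Ad_gL$. By Kostant's results, such maps exist locally. They form a torsor under the abelian sheaf $\mathcal J$ of holomorphic maps centralizing $L$. Since the centralizers are connected, there is an exponential sequence
$$
0\rightarrow\mathcal N\rightarrow\mathrm{Lie}\,\mathcal J\rightarrow\mathcal J\rightarrow0 .
$$
Here $\mathrm{Lie}\,\mathcal J$ is a holomorphic vector bundle on $\C$, so its $H^1$ vanishes. The sheaf $\mathcal N$ has finitely generated stalks and is locally constant off the finitely many zeros of $\Delta(L(w))$. A constructible sheaf on a Stein curve has no cohomology above degree one (\cite{KS}, \S10.3). Hence $H^1(\C,\mathcal J)=0$, and $g$ exists.

On the unit circle write $g=q\exp(i\zeta)$, where $q$ and $\zeta$ are smooth loops in $\Gb$ and $\g$. Both $L$ and $L'$ satisfy (\ref{eq:reality}), so $\overline g^{\,-1}g=\exp(2i\zeta)$ centralizes $L$. As $\ad(i\zeta)$ is Hermitian, $[\zeta,L]=0$.

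The Iwasawa decomposition of the loop group (\cite{PS}, Chapter 8) gives a unique factorization
$$
\exp(is\zeta)=q_s\,g_s\qquad(0\le s\le1),
$$
continuous in $s$. Here $q_s$ is a based loop in $\Gb$, and $g_s$ extends to a holomorphic map from the disc to $\Gb_\C$. Put $L_s=\Ad_{g_s}L$. On the circle $L_s=\Ad_{q_s^{-1}}L$, so $L_s$ satisfies (\ref{eq:reality}). Thus $L_s$ is a path in the fibre starting at $L$.

Finally, $gg_1^{-1}$ is holomorphic in the disc and equals $qq_1\in\Gb$ on the circle. By reflection it extends to $\mathbb P^1$, so it is a constant in $\Gb$. Hence $L_1$ and $L'$ are conjugate under the connected group $\Gb$.
\hfill Q.E.D.

\begin{prop}\label{prop:lagrangian}
Let $c\in F(\cZ)$ be regular. Then $(\mu,F)$ is a submersion along $\Lambda_c$. Both $\widetilde\Lambda_c$ and $\Lambda_c$ are compact and connected, $\Lambda_c$ is Lagrangian, and $\Gb$ acts freely on it. The quotient $\Lambda_c/\Gb$ is an $m$-dimensional torus. Its volume, measured by the flow times of the $\ell_e$ and the $H_a$, is
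\begin{equation}\label{eq:tau}
\tau=(2\pi)^m\,z^{1-|\cV|}\prod_v\beta_v .
\end{equation}
\end{prop}

\textit{Proof.} By Lemma \ref{lem:pencil}, all the $\xi_e$ are regular along $\widetilde\Lambda_c$. So the $\ell_e$ are smooth there and have independent differentials. Their flows generate an action of $T^{\cE}$, which multiplies $g_e$ on the right by the centralizer of $\xi_e$. On a level set of the $\ell_e$, the map $(A_v,B_v,C_v)_v$ is a principal $T^{\cE}$-bundle over the product of the orbits of all half-edges.

By Lemma \ref{lem:pencil}, the map $\big(A_v+B_v+C_v,(H_a)\big)$, defined on the product of the three orbits at $v$, is a submersion along the level set $\mathcal S_v$ determined by $c$. Moreover, $\Gb$ acts freely on $\mathcal S_v$. By Lemma \ref{lem:connected}, $\mathcal S_v$ is connected. Since $\widetilde\Lambda_c$ is a $T^{\cE}$-bundle over $\prod_v\mathcal S_v$, the statements on submersivity, compactness, connectedness and freeness follow.

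The $F_j$ are invariant, and they Poisson commute because the $P_j$ commute. Since $\dim\Lambda_c=n$, it is Lagrangian. The flows of the $F_j$ act locally freely, and hence transitively, on $\Lambda_c/\Gb$, which is therefore a torus.

This torus fibres over $\prod_v\mathcal S_v/\Gb$. The fibre is the quotient of $T^{\cE}$ by the image of the central gauge transformations. That image has order $z^{|\cV|-1}$, because $\Gamma$ is connected. Each copy of $T$ has volume $(2\pi)^r$. In action-angle coordinates on $M_v$, one sees that $\mathcal S_v/\Gb$ has volume $(2\pi)^N\beta_v$. This gives (\ref{eq:tau}).
\hfill Q.E.D.

\medskip

We now turn to the analysis. Put $h=1/k$. Until the last step, $c$ denotes the rescaled label, which lies in $\mathcal K$. Let $Q_1,\ldots,Q_n$ be the operators $h^{\deg F_j}P_j-c_j$, together with $h/i$ times the generators of conjugation. Then
\begin{equation}\label{eq:system}
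Q_1u=\cdots=Q_nu=0 .
\end{equation}
These are semiclassical differential operators on half-densities. Their principal symbols $q_j$ are the components of $(F-c,\mu)$, and their subprincipal symbols vanish. We refer to \cite{Zw} for the semiclassical calculus.

The sum of the quadratic Casimirs is elliptic. So (\ref{eq:system}) shows that $u$ is microlocally $O(h^\infty)$ away from $\Lambda_c$, in all Sobolev norms. If $\mathcal K$ misses $F(\cZ)$, then $\Lambda_c$ stays away from $T_1^*X$. Hence $u(1)=O(h^\infty)$, which proves i).

For the other statements, compactness allows us to assume that $c$ varies near a fixed regular point of $F(\cZ)$. All constructions below depend smoothly on $c$, so the estimates are uniform.

By a \emph{chart} we mean a composition $U$ of changes of variables and partial $h$-Fourier transforms, acting on half-densities, whose canonical transformation takes an open piece of $\Lambda_c$ to the graph of a differential $d\psi$. Such pieces cover $\Lambda_c$. Conjugation by $U$ preserves the vanishing of subprincipal symbols. A Fourier transform in variables $x'$, with dual variables $\xi'$, changes the Liouville form by $-d\langle x',\xi'\rangle$. We use this rule to fix $\psi$, given a local primitive of the Liouville form on $\Lambda_c$.

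Let $\Omega$ be the probability density on $\Lambda_c$ that is invariant under $\Gb\times\R^m$.

\begin{prop}\label{prop:wkb}
Let $u$ be any solution of (\ref{eq:system}) of norm one. In each chart we have, microlocally,
$$
Uu=e^{i\psi/h}\,\big(C_U+O(h)\big)\,\Omega^{1/2}.
$$
The remainder is $O(h)$ with all its derivatives, and $C_U$ is a constant with $|C_U|=1+O(h)$.
\end{prop}

\textit{Proof.} After a microlocal cutoff, put $\alpha=e^{-i\psi/h}Uu$. Let $Q_j'$ be the correspondingly conjugated operators. Their principal symbols have independent differentials and define the zero section. Hence they generate its ideal, and near the zero section
$$
hD_l=\sum_jB_{lj}Q_j'+hR_l ,
$$
where $D_l=-i\partial/\partial x_l$, and $B_{lj}$, $R_l$ are semiclassical operators of order zero. Thus $D_l\alpha=R_l\alpha+O(h^\infty)$ locally. The commutator of $D_l$ with an operator of order zero is again of order zero. By induction, all derivatives of $\alpha$ are locally bounded in $L^2$, and hence locally uniformly bounded.

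We may therefore apply the usual expansion
$$
Q_j'\alpha=\frac hi\,\mathcal L_{X_j}\alpha+O(h^2),
$$
where $X_j$ is the Hamiltonian field of $q_j$ along $\Lambda_c$, and $\mathcal L$ is the Lie derivative of half-densities. The $X_j$ span the tangent bundle of $\Lambda_c$ and preserve $\Omega$. So all derivatives of $\alpha/\Omega^{1/2}$ of positive order are $O(h)$, which gives the stated form of $Uu$.

Suppose two charts overlap and use the same primitive. The transformation law for the symbol of a Lagrangian state \cite{Du} gives
\begin{equation}\label{eq:maslov}
C_{U'}=e^{i\pi\sigma_{U'U}/4}\,C_U+O(h),
\end{equation}
where the locally constant integers $\sigma_{U'U}$ form the Keller--Maslov cocycle. Since $\Lambda_c$ is compact and connected, all the $|C_U|$ agree up to $O(h)$. A microlocal partition of unity then gives $1=\|u\|^2=|C_U|^2\int\Omega+O(h)$.
\hfill Q.E.D.

\medskip

It remains to evaluate $u$ at the identity. Use exponential coordinates $x\in\g^b$, and multiply $u$ by an invariant cutoff equal to one near $0$. Normalize $dx$ to agree with Haar measure at $0$. The dual measure $d\xi$ on $\cZ$ is then $(2\pi)^n$ times the Plancherel measure. Let $\widehat u$ be the unitary $h$-Fourier transform of $u$.

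The intersection of $\Lambda_c$ with $\{x=0\}$ is the union of the orbits $y\in\cT(c)$. Hence
\begin{equation}\label{eq:split}
u(1)=\sum_{y\in\cT(c)}I_y+O(h^\infty),\qquad
I_y=(2\pi h)^{-n/2}\int_{\cZ}\chi_y\,\widehat u\,d\xi ,
\end{equation}
where $\chi_y$ is an invariant cutoff supported near $y$, and equal to one on a smaller neighbourhood.

\begin{lem}\label{lem:value}
There is a chart $U_y$ along $y$ such that
$$
I_y=h^{-D/2}\left(\frac{(2\pi)^m\,\nu(y)}{\tau}\right)^{1/2}
e^{i\psi_y/h}\,\big(C_{U_y}+O(h)\big),
$$
where $\psi_y$ is the value on $y$ of the chosen primitive of the Liouville form.
\end{lem}

\textit{Proof.} Since $c$ is regular, a neighbourhood of $y$ in $\cZ$ is equivariantly diffeomorphic to the product of $\Gb$ and an open set of $\R^m$. As the second coordinate we take $\eta=F(\xi)$, expressed in the coordinates of Definition \ref{def:amplitude}. Then
$$
d\xi=(2\pi)^n\,\nu(\eta)\,dg\,d\eta ,
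$$
where $dg$ is the Haar probability measure on $\Gb$, and $\nu(c)=\nu(y)$. In these coordinates the half-density $\widehat u$ is represented by $\phi=\big((2\pi)^n\nu\big)^{1/2}\,\widehat u$, which does not depend on $g$.

Let $U_y$ consist of the Fourier transform in $x$, this change of variables, and the Fourier transform from $\eta$ to its dual variable $p$. Write $\widetilde\phi(p)$ for the transform of $\phi$, after a cutoff in $\eta$ equal to one on the support of $\chi_y$.

In the cotangent coordinates associated to $(g,\eta)$, the equation $\mu=0$ says that the momentum dual to $g$ vanishes. On this locus, $x=0$ is equivalent to $p=0$, and there $F=\eta$. Hence $\partial F/\partial\eta$ is the identity matrix along $y$. It follows that near $y$ the Lagrangian $\Lambda_c$ is a graph over the variables $(g,p)$, so that $U_y$ is a chart.

Hamilton's equations $\dot p=-\partial F/\partial\eta$ also show that the density of flow times equals $dp$ at $p=0$. So $\Omega=\tau^{-1}dg\,dp$ there. The corrections $\langle x,\xi\rangle$ and $\langle\eta,p\rangle$ to the primitive vanish on $y$. Proposition \ref{prop:wkb} therefore gives
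$$
\widetilde\phi(0)=\tau^{-1/2}e^{i\psi_y/h}\big(C_{U_y}+O(h)\big).
$$

Put $\chi'=\chi_y\cdot\big((2\pi)^n\nu\big)^{1/2}$, a function of $\eta$. Then
$$
I_y=(2\pi h)^{-n/2}\int\chi'\phi\,d\eta
=(2\pi h)^{(m-n)/2}\,\big(\chi'(-hD_p)\,\widetilde\phi\,\big)(0).
$$
On the state $\widetilde\phi$, the operator $\chi'(-hD_p)$ acts at $p=0$ as multiplication by $\chi'(c)$, up to $O(h)$. Since $n-m=D$, the formula follows.
\hfill Q.E.D.

\medskip

Given a path $\gamma$ from $y_0$ to $y$, cover its projection to $\Lambda_c$ by a chain of charts leading from $U_{y_0}$ to $U_y$. The index $\sigma(\gamma)$ is the sum, modulo $8$, of the integers in (\ref{eq:maslov}) along the chain. Continuing the primitive along $\gamma$, we obtain
$$
C_{U_y}e^{i\psi_y/h}=C_{U_{y_0}}e^{i\psi_{y_0}/h}\,
e^{iS(\gamma)/h+i\pi\sigma(\gamma)/4}+O(h).
$$

We now undo the rescaling. The action is homogeneous of degree $1$, and $\nu/\tau$ is homogeneous of degree $D$. By (\ref{eq:tau}), $(2\pi)^m\nu/\tau=z^{|\cV|-1}\nu/\prod_v\beta_v$. Insert Lemma \ref{lem:value} in (\ref{eq:split}), and divide by the factor in (\ref{eq:norm}). This factor is of exact order $k^{|\cE|(D-r)/4}$, because the rescaled $\ell_e$ stay away from the walls. This proves ii).

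For iii), consider the antiunitary involution $Ju(g)=\overline{u(\theta g)}$. By (\ref{eq:parity}) it commutes with the $P_j$, so it preserves the solutions of (\ref{eq:system}). For small $h$ these solutions form a line. Indeed, by Proposition \ref{prop:wkb}, the value of the microlocalized state $Uu$ at a point is a linear functional which vanishes on no non-zero solution.

After changing the phase of one $\iota_v$, we may thus assume $Ju=u$. Then $u(1)$ is real and $\widehat u(-\theta\xi)=\overline{\widehat u(\xi)}$. For symmetric cutoffs this gives $I_{y^\dagger}=\overline{I_y}$. By the above, twice the argument of $I_y$ equals $S(\gamma_y')+\pi\sigma(\gamma'_y)/4+O(h)$ modulo $2\pi$. This yields the cosine formula, provided that $y^\dagger\ne y$.

Suppose that $y^\dagger=y$. The map $F$ is invariant under $-\theta$ and separates the orbits near $y$. So every $\xi\in\cZ$ near $y$ would be conjugate to $-\theta\xi$. But if $b\ge3$, the non-zero invariant polynomial $\langle[\xi_1,\xi_2],\xi_3\rangle$ on $\g^b$ changes sign under $-\theta$, and it cannot vanish on an open set.
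\hfill Q.E.D.

\section{Proof of Theorem \ref{thm:tetra}}

Let $W=H^1(K_4;\R)\cong\R^3$, so that $\cZ=\mathrm{Hom}(W,\g)$. Each edge defines a vector $w_e\in W$, and $L\in\cZ$ has components $\xi_e=L(w_e)$. The three vectors at a vertex $v$ span a plane $\{l_v=0\}$. These planes give four lines in general position in $\mathbb P(W)$, which meet in pairs at the six points $w_e$.

Put $Q=l_1l_2l_3l_4$, and let $\mathcal P_d$ be the space of forms of degree $d$ on $W$. The $4d_i-2$ components of $F(L)$ that come from $f_i$ describe the restriction of $f_i\circ L$ to the four lines. For $d\ge2$, the space $\mathcal P_d/Q\,\mathcal P_{d-4}$ has dimension $4d-2$. We may therefore identify
\begin{equation}\label{eq:identify}
\R^m=\bigoplus_i\mathcal P_{d_i}/Q\,\mathcal P_{d_i-4},\qquad
F(L)=\big(f_i\circ L\bmod Q\big)_i .
\end{equation}

\begin{prop}\label{prop:dominant}
The map $F|_{\cZ}$ is a submersion at some point.
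\end{prop}

The proof uses the following variant of Fischer's decomposition of polynomials.

\begin{lem}\label{lem:fischer}
There is a Euclidean metric on $W$ whose Laplacian $\Box$ satisfies
$$
\mathcal P_d=\ker\Box^2\oplus Q\,\mathcal P_{d-4}\qquad(d=d_1,\ldots,d_r).
$$
\end{lem}

\textit{Proof.} For $d<4$ there is nothing to prove. For $d\ge4$ we need $f\mapsto\Box^2(Qf)$ to be invertible on $\mathcal P_{d-4}$. Let $\Box$ range over all complex homogeneous second order operators with constant coefficients, and let the $l_v$ range over all complex linear forms. Invertibility is a Zariski open condition. It holds for $\Box=\partial_1\partial_2$ and $Q=w_1^2w_2^2$, where the map is diagonal on monomials with positive entries.

The condition is invariant under $GL_3(\C)$ and under rescaling of the $l_v$, and these operations are transitive on quadruples in general position. So for our $Q$ it holds on a non-empty Zariski open set of operators $\Box$. The intersection of these sets over $d=d_1,\ldots,d_r$ contains a real positive definite operator.
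\hfill Q.E.D.

\medskip

\textit{Proof of Proposition \ref{prop:dominant}.} Let $\mathfrak s\subseteq\g$ be a principal $\mathfrak{su}(2)$. Give $W$ the metric of Lemma \ref{lem:fischer}, and let $L:W\rightarrow\mathfrak s$ be an isometry. Let $q$ be the quadratic form of the metric, and $\cH_j$ the space of harmonic forms of degree $j$. By \cite{K1}, the component $\g^{(j)}$ of $\g$ of type $\cH_j$ under $\mathfrak s$ has multiplicity $\#\{i:d_i=j+1\}$.

For $Y\in\g$, the function $df_i(L(w))\,Y$ is a form of degree $d_i-1$ in $w$, and it depends equivariantly on $Y$. Recall that $\mathcal P_{d-1}=\cH_{d-1}\oplus q\,\cH_{d-3}\oplus\cdots$. So for $Y\in\g^{(j)}$ this form vanishes if $d_i<j+1$, is harmonic if $d_i=j+1$, and is divisible by $q$ if $d_i>j+1$.

The resulting map
$$
\g^{(j)}\rightarrow\bigoplus_{d_i=j+1}\cH_j
$$
is bijective. Otherwise, by Schur's lemma, some non-zero combination $f$ of the $f_i$ of degree $j+1$ would have $df(L(w))$ divisible by $q$. Then $df$ would vanish at a non-zero nilpotent element of $\mathfrak s_\C$. This is impossible, since such an element is regular in $\g_\C$.

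Now restrict the differential of $L\mapsto(f_i\circ L)_i$ to $\mathrm{Hom}(W,\g^{(j)})$. Its components of degree less than $j+1$ vanish. Its image in the components of degree $j+1$ is the direct sum of one copy, for each $i$ with $d_i=j+1$, of
$$
\cH_1\cdot\cH_j=\cH_{j+1}\oplus q\,\cH_{j-1}=\ker\big(\Box^2|_{\mathcal P_{j+1}}\big).
$$
By Lemma \ref{lem:fischer}, this space maps onto $\mathcal P_{j+1}/Q\,\mathcal P_{j-3}$. So the differential of (\ref{eq:identify}) at $L$ is block triangular with surjective diagonal blocks.
\hfill Q.E.D.

\medskip

It follows that $F(\cZ)$ has non-empty interior. The critical values of the polynomial map $F|_{\cZ}$ lie in a proper algebraic subset of $\R^m$. The polynomial $\Delta$ is reduced, so its restriction to a general plane of $\g$ has no repeated factor. Hence condition 1 of Definition \ref{def:regular} also fails only on a proper algebraic subset.

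Let $c\in F(\cZ)$ be regular, and let $y\in\cT(c)$. In the chart $U_y$ of Lemma \ref{lem:value}, take the state $\chi(p)\,e^{i\psi(p)/h}$, where $\chi$ is a bump function supported near $0$. Transferring it back to $X$ gives an invariant function $u_h$ with
$$
\big\|(h^{\deg F_j}P_j-c_j)u_h\big\|=O(h)\,\|u_h\|\qquad(j=1,\ldots,m).
$$
By the Peter--Weyl theorem, the functions (\ref{eq:norm}) of Gaudin colourings form an orthonormal basis of the invariant functions on $X$. Hence some label, dilated by $h$, lies within $O(h)$ of $c$. This proves i).

Suppose now that $G=SU(3)$. The degrees are $2$ and $3$, so no reduction modulo $Q$ takes place in (\ref{eq:identify}). This gives the identification of $c$ with $p_c$.

Assume that the surface $p_c=0$ is smooth, and let $\det(t+L(w))=p_c$. A point at which $t+L(w)$ has corank at least two would be singular on the surface. So $L(w)$ is regular for every complex $w\neq0$. Its centralizer is spanned by $L(w)$ and the traceless part of $L(w)^2$. The analogue of (\ref{eq:sequence}) on $\mathbb P^2$ is therefore the exact sequence
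$$
0\rightarrow\cO(-1)\oplus\cO(-2)\rightarrow\g_\C\otimes\cO\rightarrow\g_\C\otimes\cO(1)
\rightarrow\cO(2)\oplus\cO(3)\rightarrow0 .
$$
The groups $H^1(\cO)$ and $H^2(\cO(-1)\oplus\cO(-2))$ vanish. Hence the map to $\cO(2)\oplus\cO(3)$ is onto on global sections, and $c$ is a regular value of $F|_{\cZ}$.

If $p_c(\cdot,w)$ has a non-real root for some real $w$, then no Hermitian $L$ exists. Otherwise the roots are real, and they are simple for $w\neq0$, because a multiple root of a hyperbolic polynomial is a singular point of its zero set. The real locus of the surface then consists of a projective plane and a sphere, and the sphere encloses the point $w=0$. This is Segre's type $F_5$.

By \cite{BK}, Theorem 6.4, a smooth real cubic surface of this type has exactly $16$ definite self-adjoint determinantal representations $M(t,w)$, up to multiplication on both sides by constant invertible matrices. The set where such an $M$ is definite is a convex component of the complement of the real locus. It is thus the interior of the sphere, and it contains the point $w=0$. After a congruence and a change of sign, $M=t+L(w)$ with $L$ Hermitian and $\det M=p_c$. In particular, $L$ is traceless.

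Two such normalized representations are equivalent exactly when the maps $L$ are similar. For Hermitian matrices, this means that they are unitarily similar. Hence $\cT(c)$ has $16$ elements.
\hfill Q.E.D.

\end{document}
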